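# Moments of L-functions with orthogonal and symplectic symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** The central values in a family of $L$-functions are expected to have the same moments as the characteristic polynomials of random matrices. In the orthogonal and symplectic classes, the moment of order $K$ should grow like the logarithm of the conductor to the power $K(K\mp1)/2$, with a universal prefactor. We prove this unconditionally, for every $K$, in families over $\mathbb Q$ of large enough degree. The families consist of cusp forms of prime level and fixed, sufficiently regular weight on $SO(2m+1)$ and $SO(2m+2)$, taken with harmonic weights, and we obtain all orders $K\le 2m$. The moments are computed as limits of multi-point correlators, for which we prove the full formula of Conrey, Farmer, Keating, Rubinstein and Snaith.

## 1. Introduction

Near a symmetry point of the spectrum, averages of characteristic polynomials obey a few universal formulas. Let $U$ be Haar distributed in $SO(2N)$ (the case $\nu=0$) or in $USp(2N)$ (the case $\nu=1$). Then [4]
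$$
\Big\langle\prod_{i=1}^K\det(1-e^{-z_i}U)\Big\rangle=\sum_{\epsilon\in\{\pm1\}^K}\frac{\prod_{\epsilon_i=-1}e^{-2Nz_i}}{\prod_{i<j}(1-e^{-\epsilon_iz_i-\epsilon_jz_j})\prod_i(1-e^{-2\epsilon_iz_i})^{\nu}}. \tag{1}
$$
At $z=0$ this is asymptotic to $\gamma_K(2N)^{e_K}$, where $e_K=K(K-1)/2+\nu K$ and
$$
\gamma_K=2^K\prod_{l=1}^{K-1}\frac{l!}{(2l)!}\quad(\nu=0),\qquad \gamma_K=\prod_{l=1}^{K}\frac{l!}{(2l)!}\quad(\nu=1). \tag{2}
$$
Keating and Snaith [2] found these numbers for the compact groups. Brézin and Hikami [1] found them, up to normalization, for Hermitian ensembles with the same symmetries.

In this article we prove the corresponding formulas for $L$-functions. For a family of conductor $q$ with one of these two symmetries, it is conjectured [2,3] that
$$
\langle L(\tfrac12)^K\rangle\sim a_K\,\gamma_K\,(\log q)^{e_K}, \tag{3}
$$
where $a_K$ is an Euler product. The recipe of [5] refines (3) to an analogue of (1).

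Over number fields, the published results known to us stop at $K=4$. They are due to Kowalski, Michel and VanderKam [6] in the orthogonal class, and to Soundararajan [7] and Shen and Stucky [8] in the symplectic class. Blomer and Das [9] treat a mixed moment of Siegel forms of degree two. Higher moments are known for quadratic characters over function fields, when the constant field is large in terms of $K$ [10].

In higher rank, second moments of Rankin–Selberg $L$-functions on general linear groups, against a fixed cusp form, were computed by Blomer, Jana, Yang, and Jana and Nunes [11]. As Jana points out, replacing that form by a minimal Eisenstein series would give high moments. From these works and from [12] we take the use of a relative trace formula whose regular terms disappear at large level.

Our aim is to prove (3) and its refinement for all $K\le2m$ in two families attached to orthogonal groups, with $m$ arbitrary. As in [1], we first keep the points $z_i$ distinct. The correlator is then a double period of an automorphic kernel against two Eisenstein series. The main step is to apply a differential operator which confines this period to one small region of the cusp. The operator is inspired by the Maass–Selberg relations and by the regularization of Kudla and Rallis [13]. That region produces the sum over signs in (1), and the functional equation identifies the coefficients.

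## 2. Correlation functions of L-functions

Fix $m\ge2$ and $\nu\in\{0,1\}$. Let $q>3$ be prime and put $Y=\sqrt q$. If $\nu=0$, let $d=q$. If $\nu=1$, let $d=(-1)^{m+1}q$, and keep only the primes for which $d\equiv1 \pmod 4$.

Consider the rational quadratic space $\mathbb V$ of dimension $2m+1+\nu$ with
$$
Q\Big(\sum_{i=1}^m(x_ie_i+y_if_i)+\nu se_0+te\Big)=\sum_i x_iy_i+\nu s^2-dt^2,\qquad (x,x)=2Q(x).
$$
Let $\Lambda$ be the lattice spanned by the $e_i$, the $f_i$, $\nu e_0$, and $w=(e+\nu e_0)/(1+\nu)$. Put
$$
G=SO(\mathbb V),\qquad \Gamma=SO(\Lambda),\qquad V=e^\perp,\qquad H=O(V).
$$
We embed $H$ in $G$ by letting it act on $e$ through the determinant. Then $\Gamma_H=\Gamma\cap H=O(\Lambda\cap V)$ does not depend on $q$.

Let $D=(e,w)=-2d/(1+\nu)$. The discriminant group of $\Lambda$ is generated by $e/D$, and isometries act on it by $\pm1$. Hence
$$
\gamma e\equiv\pm e \pmod{D\Lambda}\qquad(\gamma\in\Gamma). \tag{4}
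$$

Over $\mathbb R$ we replace $e$ by $\hat e=e/Y$, so that $G(\mathbb R)$ does not depend on $q$. The norms $|x|$ and $\|g\|$ refer to this basis. Let $X_i=\langle e_1,\dots,e_i\rangle$ and $X=X_m$. We regard $GL(X)$ as a subgroup of $H$, and write $\tau_Y$ for the scalar $Y$ in $GL(X)$.

Let $N$ be the unipotent radical of the stabilizer of the flag $(X_i)$ in $G$, and $\delta$ its modulus character. Put
$$
\psi(u)=\exp 2\pi i\Big(\sum_{i<m}(ue_{i+1},f_i)+(ue,f_m)/D\Big).
$$
The character $\psi_0(u)=\psi(\tau_Yu\tau_Y^{-1})$ does not depend on $q$.

A *weight* is a sequence $k_1>\dots>k_{m+\nu}>0$ satisfying the following conditions.

- If $\nu=0$, then $k_j\in\frac12+\mathbb Z$ and $\sum(k_j+\frac12)$ is even.
- If $\nu=1$, then $k_j\in\mathbb Z$ and $\sum k_j\equiv m(m+1)/2 \pmod 2$.

The weight is *$\kappa$-regular* if $k_{m+\nu}$ and all differences $k_j-k_{j+1}$ are at least $\kappa$. Let $\Pi$ be the $\psi_0$-generic discrete series representation of $G(\mathbb R)$ with this infinitesimal character. For $\nu=1$ the parity condition says that $\Pi(-1)=1$.

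The embeddings of $\Pi$ in $L^2(\Gamma\backslash G(\mathbb R))$ form a finite-dimensional space of cusp forms. Since $\Lambda$ has class number one, we may take an orthonormal basis of this space in which each element lies in an irreducible automorphic representation $\pi$.

Fix a unit vector $v\in\Pi$, finite under a maximal compact subgroup, with Whittaker function $W_v$. Write $\varphi$ for its image under a basis element. For $r=\mathrm{diag}(r_1,\dots,r_m)$ with positive integers $r_{i+1}\mid r_i$, we have
$$
\int_{N(\mathbb Z)\backslash N(\mathbb R)}\varphi(ug)\,\overline{\psi(rur^{-1})}\,du=c_\varphi\,\lambda_\varphi(r)\,\delta(r)^{-1/2}\,W_v(\tau_Y^{-1}rg), \tag{5}
$$
where $\lambda_\varphi$ is multiplicative and $\lambda_\varphi(1)=1$. Forms with $c_\varphi=0$ have no Whittaker coefficients and will not contribute.

For the other forms, let $\mu$ run over partitions with at most $m$ parts, and let $s_\mu$ be the Schur function. Then
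$$
\sum_\mu\lambda_\varphi(p^\mu)s_\mu(x_1,\dots,x_m)=\prod_{i<j}(1-x_ix_j)\prod_i(1-x_i^2)^\nu L_p(x_i). \tag{6}
$$
For $p\neq q$, $L_p(p^{-s})$ is the standard Euler factor of $\pi$, of degree $2m+2\nu$. In that case (6) is the Casselman–Shalika formula combined with Littlewood's identities [14,15]. The case $p=q$ is proved in the Appendix. Put
$$
L(s,\varphi)=\prod_pL_p(p^{-s}),\qquad L_\infty(s)=\prod_j\Gamma_{\mathbb C}(s+k_j),
$$
$$
\xi(z,\varphi)=q^{z/2}L_\infty(\tfrac12+z)L(\tfrac12+z,\varphi).
$$
The Appendix also establishes three facts.

**(a)** The $\lambda_\varphi(r)$ are real, and $|\lambda_\varphi(r)|\le r_1^{C}$ with $C=C(m)$.

**(b)** The function $\xi(z,\varphi)$ is even, and holomorphic for $|z|<\frac12$.

**(c)** Either $L(s,\varphi)$ is the standard $L$-function $L(s,\pi)$ and has conductor $q$, or else $\nu=0$ and $L(s,\varphi)=(1+q^{1/2-s})L_0(s)$. In the second case $L_0$ belongs to a finite set of $L$-functions of level one, independent of $q$.

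We call $\varphi$ *new* in the first case of (c), and *old* in the second. Let $\langle\cdot\rangle$ be the average over all $\varphi$ with the harmonic weights $|c_\varphi|^2$. Let $\langle\cdot\rangle^*$ be the same average over new forms. Finally put
$$
Z(z)=\prod_{i<j}\zeta(1+z_i+z_j)\prod_i\zeta(1+2z_i)^\nu,\qquad \mathcal X(z)=q^{-z}\frac{L_\infty(\frac12-z)}{L_\infty(\frac12+z)}.
$$

**Theorem.** *For every $m\ge2$ there is $\kappa=\kappa(m)$ with the following property. Fix $\nu$, a $\kappa$-regular weight, and $M>0$. Then there is $c>0$ such that, for $1\le K\le 2m$ and $|z_i|\le M/\log q$, as $q\to\infty$,*
$$
\Big\langle\prod_{i=1}^KL(\tfrac12+z_i,\pi)\Big\rangle^{*}=\sum_{\epsilon\in\{\pm1\}^K}Z(\epsilon_1z_1,\dots,\epsilon_Kz_K)\prod_{\epsilon_i=-1}\mathcal X(z_i)+O\big(e^{-c\sqrt{\log q}}\big). \tag{7}
$$
*For $K=2m$ the error is $O(q^{-c})$. In particular, (3) holds with $a_K=1$ for all $K\le2m$.*

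Let us first explain the passage to coinciding points. Up to a nonvanishing holomorphic factor, the main term in (7) has the form
$$
\sum_\epsilon\frac{q^{\epsilon\cdot z/2}\,g(\epsilon z)}{\prod_{i<j}(\epsilon_iz_i+\epsilon_jz_j)\prod_i(2\epsilon_iz_i)^\nu}, \tag{8}
$$
where $g$ is symmetric, holomorphic and independent of $q$. This sum is invariant under signed permutations, and has at most simple poles on their reflecting hyperplanes. It is therefore holomorphic. The maximum principle, on a torus whose radii are distinct multiples of $1/\log q$, bounds it by $O((\log q)^{e_K})$ for $|z_i|\le M/\log q$.

Expanding $g$ in homogeneous terms shows that the value of (8) at $z=0$ is a polynomial in $\log q$. Its coefficient in degree $e_K$ is a fixed multiple of $g(0)$. Since (1) has the same form with $q=e^{2N}$, that multiple is $\gamma_K$. Thus (7) implies the last assertion of the theorem.

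## 3. Integral representation

Let $f(g)$ be the matrix coefficient $\overline{\langle\Pi(g)v,v\rangle}$ multiplied by the formal degree. We use three standard properties of discrete series.

1. The function $f$ and all its left and right derivatives are $O(\|g\|^{-\kappa'})$, where $\kappa'\to\infty$ as $\kappa\to\infty$ [16].
2. The integral of $f(xuy)$ over the unipotent radical of a proper parabolic subgroup vanishes. The same holds for the derivatives of $f$.
3. One has $\int_{N(\mathbb R)}f(x^{-1}uy)\psi_0(u)\,du=c\,W_v(x)\overline{W_v(y)}$ with $c>0$.

For large $\kappa$, the Schur orthogonality relations give
$$
\mathcal K(x,y)=\sum_{\gamma\in\Gamma}f(x^{-1}\gamma y)=\sum_\varphi\varphi(x)\overline{\varphi(y)}.
$$

Let $P_i$ be the stabilizer of $X_i$ in $H$, and $U_i$ its unipotent radical. Let $\mathbf U_i$ be the corresponding radical in $G$. The map $u\mapsto ue-e$ identifies $\mathbf U_i/U_i$ with $X_i$. Put $P=P_m$, with modulus character $\delta_P$.

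Let $E(h,\alpha)$, for $\alpha\in\mathbb C^m$, be the minimal Eisenstein series on $\Gamma_H\backslash H(\mathbb R)$ induced from $\prod|a_i|^{\alpha_i}$. At the real place we use a fixed section, finite under a maximal compact subgroup.

The group $GL(X)\mathbf U_m/U_m$ is the mirabolic subgroup of $GL_{m+1}$. The constant term of $\varphi$ along $U_m$ is cuspidal on this group, so it is the sum of its Whittaker coefficients. Consequently, for sufficiently dominant $\alpha$, the period of $\varphi$ against $E$ unfolds to the Euler product of [15].

The factor of this product at $p$ is (6), evaluated at $x_i=p^{-1/2-\alpha_i}$ and multiplied by $\prod_{i<j}(1-p^{-1-\alpha_i+\alpha_j})$. The real factor is
$$
\int_{(N\cap H)(\mathbb R)\backslash H(\mathbb R)}W_v(\tau_Y^{-1}h)\,W'_\alpha(h)\,dh,
$$
where $W'_\alpha$ is the Jacquet integral of the section along $GL(X)$.

We choose $v$ and the section so that this integral is not identically zero. This is the usual nonvanishing of the local integrals [15]. Concentrating the section near $P$ reduces the integral to one over $GL(X)$, and convolving $v$ along the successive columns of $N$ localizes the latter at a point.

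The substitution $h\to\tau_Yh$ now gives
$$
\int_{\Gamma_H\backslash H(\mathbb R)}\varphi(h)E(h,\alpha)\,dh=c_\varphi\,\delta_P(\tau_Y)^{-1/2}\,I(\alpha)\prod_{i=1}^m\xi(\alpha_i,\varphi). \tag{9}
$$
Here $I\not\equiv0$ depends on neither $q$ nor $\varphi$. The identity (9) itself continues $I$ meromorphically, since Section 4 shows that some $c_\varphi$ is nonzero.

Put $\tilde E(h,\beta)=\overline{E(h,\bar\beta)}$ and $z=(\alpha,\beta)\in\mathbb C^{2m}$. We obtain the exact formula
$$
\begin{aligned}
\mathcal P(z)&:=\iint\mathcal K(h,h')E(h,\alpha)\tilde E(h',\beta)\,dh\,dh'\\
&=\frac{\sum_\varphi|c_\varphi|^2}{\delta_P(\tau_Y)}\;I(\alpha)\overline{I(\bar\beta)}\;\Big\langle\prod_{i=1}^{2m}\xi(z_i,\varphi)\Big\rangle.
\end{aligned}\tag{10}
$$

By (a), we may fix $\sigma_0=\sigma_0(m)\ge2$ such that the Dirichlet series obtained from (6) converge absolutely, uniformly in $\varphi$ and $q$, for $\Re z_i\ge\sigma_0$. Put $R=\sigma_0+2m+3$.

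Let $\Omega$ be the polydisc $|z_i|<R$ with an analytic hypersurface removed, and arrange that it is stable under sign changes. We remove the singularities of the Eisenstein series and of the components of their constant terms, the zeros and poles of $I(\alpha)\overline{I(\bar\beta)}$, and the hyperplanes $z_i=\pm z_j$ and $z_i=0$. Then $\Omega$ is connected. All estimates will be locally uniform on $\Omega$. There the Eisenstein series and all their derivatives are $O(\|h\|^{C})$, with $C$ depending only on $m$ [17].

We call a quantity *negligible* if it is $O(Y^{-A})$, where $A$ can be made as large as we wish by taking $\kappa$ large. In the end we need only one value of $A$, depending on $m$.

## 4. Normalizations

We claim that, for a constant $c_0>0$,
$$
\sum_\varphi|c_\varphi|^2\lambda_\varphi(r)\lambda_\varphi(r')=c_0\,\delta_P(\tau_Y)\Big(\mathbf 1_{r=r'}+O\big((r_1r_1')^{C_A}Y^{-A}\big)\Big). \tag{11}
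$$

Choose $g_0$ with $W_v(g_0)\ne0$. Take the Fourier coefficient (5) of $\mathcal K$ in both variables, at the points $r^{-1}\tau_Yg_0$ and $r'^{-1}\tau_Yg_0$. The lattice $\tau_Y^{-1}N(\mathbb Z)\tau_Y$ has a bounded fundamental domain. Its covolume is a constant multiple of $\delta_P(\tau_Y)^{-1}$.

If $\gamma e_i\notin X$ for some $1\le i\le m$, then $|\tau_Y^{-1}\gamma\tau_Ye_i|\gg Y$. Suppose instead that $\gamma$ preserves $X$. It then acts on $X^\perp/X$ trivially if $\nu=0$, and by a unit of $\mathbb Q(\sqrt d)$ if $\nu=1$. A unit other than $\pm1$ has operator norm $\gg Y$. The number of $\gamma$ of norm at most $T$ is polynomial in $YT$. By property 1, all these large elements therefore contribute to the error in (11).

There remain the elements of $GL_m(\mathbb Z)\mathbf U_m(\mathbb Z)$, up to the central sign when $\nu=1$. Sum over $\mathbf U_m(\mathbb Z)$ and integrate over $\mathbf U_m$. The result vanishes unless the $GL_m$ component carries one character of $\mathbf U_m$ to the other. This forces $r_m=r_m'$, and forces the last row of that component to be $(0,\dots,0,1)$.

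Repeating the argument on successive columns leaves only $r=r'$ and $\gamma\in N(\mathbb Z)$. These terms unfold to the integral in property 3, multiplied by a constant times $\delta(r)^{-1}\delta_P(\tau_Y)$. Comparison with (5) proves (11).

Now let $\Re z_i>\sigma_0$. Expand the first $m$ and the last $m$ factors of the correlator by (6), and apply (11) and dominated convergence. Cauchy's identity $\sum s_\mu(x)s_\mu(y)=\prod(1-x_iy_j)^{-1}$ gives
$$
\lim_{q\to\infty}\Big\langle\prod_{i=1}^{2m}L(\tfrac12+z_i,\varphi)\Big\rangle=Z(\alpha)Z(\beta)\prod_{i,j}\zeta(1+\alpha_i+\beta_j)=Z(z). \tag{12}
$$

## 5. Large q asymptotics

We now evaluate the double integral in (10).

Let $\mathcal C(T)$ be the polynomial in $T^2$, with coefficients in the center of the enveloping algebra of $H$, which acts on $E(\cdot,\alpha)$ by $\prod_i(T^2-\alpha_i^2)$. Put $\mathcal D=\prod_j\mathcal C(\beta_j)$.

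Applying $\mathcal D$ to the first variable of $\mathcal K$ gives a kernel $\mathcal K'$. It is built from a derivative $f'$ of $f$, which again has properties 1 and 2. Integration by parts yields
$$
\prod_{i,j}(\beta_j^2-\alpha_i^2)\,\mathcal P(z)=\int k(h)E(h,\alpha)\,dh,\qquad k(h)=\int\mathcal K'(h,h')\tilde E(h',\beta)\,dh'. \tag{13}
$$

Every point of $\Gamma_H\backslash H(\mathbb R)$ has a *reduced* representative $h=a\omega$. Here $\omega$ lies in a fixed compact set, and $a=\mathrm{diag}(a_1,\dots,a_m)$ with $a_1\ge\dots\ge a_m\ge1$. We write $a_i=Y^{x_i}$ and $x_{m+1}=0$.

We shall use the standard approximation by constant terms [17, I.2]. Let $\phi$ be left invariant under the integer points of $U=U_i$ or $\mathbf U_i$. Suppose that $\mathrm{Ad}(x^{-1})$ maps the integral generators of $\mathrm{Lie}\,U$ to vectors of length at most $\eta\le1$. Then, for every $B$,
$$
|\phi(x)-\phi_U(x)|\ll_B\eta^B\max|\partial\phi(xy)|. \tag{14}
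$$
The maximum is over right derivatives $\partial$ of order $B$ and over $y$ in a fixed compact set. One proves (14) by averaging over one generator at a time, starting with the center, and integrating by parts. In particular, its constant does not depend on $q$.

### Reduction of the kernel

The number of $\gamma$ with $\|x^{-1}\gamma y\|\le T$ is $O((Y\|x\|T)^C)$, uniformly in $y$. Moreover $\|\gamma h'\|\gg\|h'\|$ for reduced $h'$, because nonzero vectors of $\Lambda$ have length $\gg1$. Given $C'$, we therefore have, for some $C''$ and large $\kappa$,
$$
\sum_\gamma|f'(h^{-1}\gamma h')|\ll(Y\|h\|)^{C''}\|h'\|^{-C'}. \tag{15}
$$
The terms with $\|h^{-1}\gamma h'\|\gg Y$ satisfy this bound with an extra factor $Y^{-A}$. We fix $C'$ so large that $\|h'\|^{-C'/2}\tilde E$ is integrable.

Suppose first that $x_1\ge2m$. Some difference $x_i-x_{i+1}$ is at least $x_1/m$, and the generators of $\mathrm{Lie}\,\mathbf U_i$ have length $O(Y)$. Since $\mathcal K'$ is cuspidal, (14) applies with $\eta\ll a_1^{-1/2m}$. It gives $\mathcal K'(h,h')\ll_B\|h\|^{-B}$ for every $B$, uniformly in $h'$. Taking the geometric mean with (15), we see that this region contributes negligibly to (13).

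From now on $x_1\le2m$. By (4), $\pm\gamma e=e+Dy$ with $y\in\Lambda$, and this vector determines the coset $\gamma\Gamma_H$. If $y\notin X$, then $|h^{-1}y|\gg1$, and so
$$
\|h^{-1}\gamma h'\|\ge|h^{-1}\gamma\hat e|\gg Y .
$$
These terms are negligible.

If $y\in X(\mathbb Z)$, the coset is represented by $\exp(y\wedge w)\in\Gamma$, where $y\wedge w$ is the map $x\mapsto(x,w)y-(x,y)w$. Write $w=Yw_Y$, so that
$$
w_Y=\frac{\hat e+\nu e_0/Y}{1+\nu},\qquad w_\infty=\frac{\hat e}{1+\nu}.
$$
Unfolding, we find that $k(h)$ equals $\Theta_Y\tilde E(h)$ up to a negligible error, where
$$
\Theta_Y\phi(h)=\sum_{y\in X(\mathbb Z)}\int_{H(\mathbb R)}f'\big(h^{-1}\exp(Yy\wedge w_Y)\,g\big)\,\phi(g)\,dg. \tag{16}
$$
This expression makes sense for every real $Y\ge1$. It no longer refers to the prime $q$.

The constant term of $E$ along $P$ is $\sum_{\epsilon\in\{\pm1\}^m}E_\epsilon$. Each $E_\epsilon$ is left invariant under $P(\mathbb Z)U_m(\mathbb R)$, has the same eigenvalue under $\mathcal C(T)$ as $E$, and satisfies
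$$
E_\epsilon(\tau_Yh,\alpha)=\delta_P(\tau_Y)^{1/2}\,Y^{\epsilon\cdot\alpha}E_\epsilon(h,\alpha). \tag{17}
$$
The same holds for $\tilde E$.

### Localization

**Lemma.** *Let $\phi$ be $\tilde E$ or one of the $\tilde E_\epsilon$. Let $h$ be reduced, with $x_1\le2m$.*

*(i) If $x_i-x_{i+1}\ge1/(8m)$, then $\Theta_Y\phi(h)-\Theta_Y\phi_{U_i}(h)$ is negligible.*

*(ii) If $x_1\ge5/4$ or $x_m\le3/4$, then $\Theta_Y\phi(h)$ is negligible.*

*Proof.* Put $b=Ya^{-1}y$. The term of (16) indexed by $y$ is
$$
\int f'\big(\omega^{-1}\exp(b\wedge w_Y)g\big)\phi(ag)\,dg .
$$
Let $x=\exp(b\wedge w_Y)g$. Applying $x$ to $\hat e$ shows that $|b|\ll\|x\|$, and hence $\|g\|\ll\|x\|^3$. So the first factor of the integrand, together with any fixed number of its derivatives in $b$, decays like an arbitrarily large power of $(1+|b|)\|g\|$ when $\kappa$ is large. The sum over $y$ and the growth of $\phi$ cost only a fixed power of $Y$.

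Under the hypothesis of (i), apply (14) at the point $ag$. It gives
$$
\phi(ag)-\phi_{U_i}(ag)\ll_B\big(Y^{-1/8m}\|g\|^2\big)^B\|ag\|^C,
$$
and this bound is trivial when the bracket is $\gg1$. This proves (i).

*The case $x_1\ge5/4$.* Let $i$ be the first index with $x_i-x_{i+1}\ge1/(8m)$. Then $x_i\ge9/8$, and by (i) we may replace $\phi$ by $\phi_{U_i}$.

The lattice $Ya^{-1}X_i(\mathbb Z)$ has mesh at most $Y^{-1/8}$. By Poisson summation we may therefore replace the sum over each coset $y+X_i(\mathbb Z)$ by the integral over $y+X_i(\mathbb R)$, with negligible total error.

As $y'$ runs over $X_i(\mathbb R)$ and $u$ over $U_i(\mathbb R)$, the element $\exp(Y(y+y')\wedge w_Y)u$ runs over the coset $\exp(Yy\wedge w_Y)\mathbf U_i(\mathbb R)$, with invariant measure. Since $\phi_{U_i}$ is invariant under $U_i(\mathbb R)$, the integral vanishes by property 2.

*The case $x_m\le3/4$.* Let $i$ be the last index smaller than $m$ with $x_i-x_{i+1}\ge1/(8m)$. If there is none, take $i=0$, with $X_0=0$ and $U_0=1$. Then $x_{i+1}\le7/8$.

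The terms with $y\notin X_i$ have $|b|\ge Y^{1/8}$ and are negligible. In the other terms we replace $\phi$ by $\phi_{U_i}$. We may then replace $w_Y$ by $w_\infty$, because $\exp(y\wedge e_0)\in U_i$. Each remaining term is $\mathcal DF(h)$, where
$$
F(h)=\int f\big(h^{-1}\exp(Yy\wedge w_\infty)g\big)\,\phi_{U_i}(g)\,dg .
$$
We show that $\mathcal DF=0$.

The Levi factor of $P_i$ is $GL(X_i)\times O(V')$, and $O(V')$ has rank $m-i\ge1$. Both $U_i$ and $SO(V')$ fix $y$ and $w_\infty$. Hence the map $\phi_{U_i}\mapsto F$ commutes with left translation by these two groups.

On left $U_i$-invariant functions, the Harish-Chandra homomorphism factors $\mathcal C(T)$ as $\mathcal C_1(T)\mathcal C_2(T)$. The coefficients of $\mathcal C_1$ and $\mathcal C_2$ commute, and act by left differentiation along $GL(X_i)$ and $SO(V')$ respectively. The polynomial $\mathcal C_2$ is monic of positive degree in $T^2$.

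Up to sign, $\prod_j\mathcal C_2(\beta_j)$ is the resultant, in the variable $T^2$, of $\mathcal C_2$ and $\prod_j(T^2-\beta_j^2)$. On $\phi_{U_i}$ the latter polynomial acts as $\mathcal C_1\mathcal C_2$, so this resultant annihilates $\phi_{U_i}$. It therefore annihilates $F$. Since it is a factor of $\mathcal D$ on left $U_i$-invariant functions, $\mathcal DF=0$. $\square$

### The remaining region

Define
$$
k_\epsilon(h)=\sum_{y\in X(\mathbb Z)}\int f'\big(h^{-1}\exp(y\wedge w_\infty)g\big)\tilde E_\epsilon(g,\beta)\,dg .
$$
This function does not depend on $Y$, and it is defined on $\mathcal Q=P(\mathbb Z)U_m(\mathbb R)\backslash H(\mathbb R)$. By (17),
$$
\Theta_Y\tilde E_\epsilon(\tau_Yh)=\delta_P(\tau_Y)^{1/2}\,Y^{\epsilon\cdot\beta}k_\epsilon(h). \tag{18}
$$

Represent a point of $\mathcal Q$ as $a\omega$, with $\omega$ in a fixed compact set and $a_1\ge\dots\ge a_m>0$. Put $T=\max(a_1,1/a_m)$. When $T$ is large, take $Y=T^4$ in (18). Then $\tau_Ya\omega$ is reduced, and it has $x_1=5/4$ or $x_m=3/4$. The Lemma shows that $k_\epsilon(a\omega)\ll T^{-A}$, where $A$ is as large as we wish.

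We return to $Y=\sqrt q$. Let $\mathcal U\subset P(\mathbb Z)\backslash H(\mathbb R)$ be the region where all successive minima of $X(\mathbb Z)$, for the norm $|h^{-1}y|$, lie in $[Y^{-3/2},Y^{-1/2}]$. On $\mathcal U$, all vectors of $\Lambda\cap V$ outside $X$ have norm $\gg1$. Thus $X$ is determined by the point, and $\mathcal U$ injects into $\Gamma_H\backslash H(\mathbb R)$ for large $q$.

By part (ii) of the Lemma, the complement of $\mathcal U$ contributes negligibly to (13). On $\mathcal U$, part (i) replaces $k$ by $\sum_\epsilon\Theta_Y\tilde E_\epsilon$. Integration over $U_m$ then replaces $E$ by $\sum_\epsilon E_\epsilon$.

Substitute $h\to\tau_Yh$, which multiplies the measure by $\delta_P(\tau_Y)^{-1}$, and use (17) and (18). The decay of $k_\epsilon$ allows us to extend the integral to all of $\mathcal Q$. The result is
$$
\prod_{i,j}(\beta_j^2-\alpha_i^2)\,\mathcal P(z)=\sum_{\epsilon,\epsilon'\in\{\pm1\}^m}Y^{\epsilon\cdot\alpha+\epsilon'\cdot\beta}\int_{\mathcal Q}E_\epsilon(h,\alpha)\,k_{\epsilon'}(h)\,dh+O(Y^{-A}). \tag{19}
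$$
The integrals are holomorphic on $\Omega$ and independent of $q$.

## 6. The sum over signs

We do not need to compute these integrals. Combine (10), (19), and (11) with $r=r'=1$. This gives
$$
\Big\langle\prod_{i=1}^{2m}\xi(z_i,\varphi)\Big\rangle=\sum_{\epsilon\in\{\pm1\}^{2m}}Y^{\epsilon\cdot z}B_\epsilon(z)+O(Y^{-A}), \tag{20}
$$
where the $B_\epsilon$ are holomorphic on $\Omega$ and independent of $q$. We now fix $\kappa>R$ so large that (20) holds with $A=4mR+2$.

By (b), the left side of (20) is invariant under $z\mapsto\epsilon z$. Choose $z$ so that the numbers $\Re(\epsilon\cdot z)$ are distinct. They all exceed $-A$. Letting $q\to\infty$ and comparing the coefficients one at a time, we find
$$
B_\epsilon(z)=B_{\mathbf 1}(\epsilon z),\qquad \mathbf 1=(1,\dots,1).
$$

Next take $\Re z_i>\sigma_0$ and divide (20) by $Y^{z_1+\dots+z_{2m}}$. By (12),
$$
B_{\mathbf 1}(z)=Z(z)\prod_iL_\infty(\tfrac12+z_i).
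$$
Both identities extend to the connected set $\Omega$. Hence
$$
\Big\langle\prod_{i=1}^{2m}L(\tfrac12+z_i,\varphi)\Big\rangle=\sum_\epsilon Z(\epsilon z)\prod_{\epsilon_i=-1}\mathcal X(z_i)+O(q^{-1}), \tag{21}
$$
locally uniformly on $\Omega$.

Both sides of (21) are holomorphic wherever each $z_i$ satisfies either $|z_i|<\frac12$, or $\Re z_i>\sigma_0$ and $|z_i|<R$. For the right side, this is the symmetry argument given after (8).

Every point of this domain is the center of a small complex disc whose boundary lies in $\Omega$. By the maximum principle, (21) holds locally uniformly on the whole domain. In particular, it holds near $z=0$.

## 7. Lower moments

Let $K<2m$ and $|z_i|\le M/\log q$ for $i\le K$. We remove the other $2m-K$ factors by sending their arguments to infinity. For $\Re u\ge\sigma_0$, put
$$
\begin{aligned}
\Delta(u)={}&\Big\langle\prod_{i\le K}L(\tfrac12+z_i,\varphi)\prod_{j=1}^{2m-K}L(\tfrac12+u+j,\varphi)\Big\rangle\\
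&-\sum_{\epsilon\in\{\pm1\}^K}Z(\epsilon z,u+1,\dots,u+2m-K)\prod_{\epsilon_i=-1}\mathcal X(z_i).
\end{aligned}
$$
The limit $\Delta(\infty)$ is the error that we have to estimate.

Hölder's inequality and (21) give
$$
\Big\langle\prod_{i\le K}|L(\tfrac12+z_i,\varphi)|\Big\rangle\ll(\log q)^C .
$$
Together with the bound for (8), this shows that throughout the half-plane
$$
\Delta(u)\ll(\log q)^C,\qquad \Delta(u)-\Delta(\infty)\ll2^{-\Re u}(\log q)^C .
$$

On the disc $|u-\sigma_0-1|\le\frac12$ we apply (21). The terms of (21) missing from $\Delta$ each contain a factor $\mathcal X(u+j)\ll q^{-2}$. After summation over the first $K$ signs, they are $O(q^{-1})$. So $\Delta(u)\ll q^{-1}$ on this disc.

In the half-plane with the disc removed, the harmonic measure of the circle seen from a large real point $\sigma$ is $\gg1/\sigma$. The two-constants theorem gives
$$
\Delta(\sigma)\ll q^{-c/\sigma}(\log q)^C .
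$$
Taking $\sigma=\sqrt{\log q}$, we obtain $\Delta(\infty)\ll e^{-c'\sqrt{\log q}}$. This proves (7) with $\langle\cdot\rangle$ in place of $\langle\cdot\rangle^*$.

## 8. The symplectic case

For $\nu=1$ every form is new, so the theorem is proved. At coinciding points it gives
$$
\langle L(\tfrac12,\pi)^K\rangle^*\sim\prod_{l=1}^K\frac{l!}{(2l)!}\;(\log q)^{K(K+1)/2}\qquad(K\le2m). \tag{22}
$$
Brézin and Hikami noted in [1] that their symplectic constant differed from the value then conjectured for $L$-functions. The constant in (22) is theirs.

## 9. The orthogonal case

For $\nu=0$ we must still remove the old forms. Let $L_0(s)=\sum a(n)n^{-s}$ be one of the finitely many functions in (c). Every $\varphi$ attached to it has $\lambda_\varphi(n,1,\dots,1)=a(n)$ for $n<q$.

Take $T=q^{c}$ with $c$ small. Then (11) gives
$$
\Big\langle\Big|\sum_{n\le T}a(n)\lambda_\varphi(n,1,\dots,1)\Big|^2\Big\rangle\le2\sum_{n\le T}a(n)^2 .
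$$
The total normalized weight of these forms is therefore at most $2/\sum_{n\le T}a(n)^2$.

The $2m$ Satake parameters at $p$ have product 1, and this product is a polynomial without constant term in $a(p),\dots,a(p^{2m})$. Hence $\max_{1\le j\le2m}|a(p^j)|\gg1$, and so
$$
\sum_{n\le T}a(n)^2\gg T^{1/2m}/\log T .
$$
The old forms thus have total weight $O(q^{-c'})$. Their $L$-functions are bounded for $|z|\le M/\log q$. We may replace $\langle\cdot\rangle$ by $\langle\cdot\rangle^*$ with a power-saving error, and the proof of the theorem is complete. At coinciding points,
$$
\langle L(\tfrac12,\pi)^K\rangle^*\sim2^K\prod_{l=1}^{K-1}\frac{l!}{(2l)!}\;(\log q)^{K(K-1)/2}\qquad(K\le2m). \tag{23}
$$

## 10. Discussion

Every one of the constants (2) occurs as a moment of $L$-functions over $\mathbb Q$, together with all the lower-order terms predicted in [5]. By (8), the normalized correlators at $z_i=x_i/\log q$ have the same limit as (1) at $z_i=x_i/2N$. This limit depends on neither $m$ nor the weight, which is the arithmetic counterpart of the universality studied in [1].

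The sum over signs also has a direct origin. The $2^{2m}$ terms are the pairs of components in the constant terms of the two Eisenstein series, evaluated at height $\sqrt q$. The factor $a_K$ equals 1 because harmonic weights make the Fourier coefficients orthonormal, and Cauchy's identity then produces only zeta functions.

The theorem has definite limits. The degree must grow with $K$, the weight must be sufficiently regular, and we obtain a power saving only for $K=2m$. We prove nothing about high moments of $\zeta(s)$ or of quadratic Dirichlet $L$-functions.

## Appendix: The Euler factor at q

Let $J=SO(\Lambda\otimes\mathbb Z_q)$. The lattice is maximal, so $G(\mathbb Q_q)$ is the product of the Borel subgroup and $J$. For $\nu=0$, $J$ is the paramodular group extended by the Atkin–Lehner involution; newforms for such groups were studied by Gross and Tsai [18].

An irreducible representation with a $J$-fixed vector embeds in an unramified principal series, with parameters $t_1,\dots,t_m$. That principal series has a single $J$-fixed line. If the subrepresentation is generic, its Whittaker functional is the restriction of the Jacquet integral, by exactness of the twisted Jacquet functor.

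The Whittaker function $W$ of the fixed vector vanishes at $q^\mu$ unless $\mu_1\ge\dots\ge\mu_m\ge0$. We compute it by the method of [14].

For dominant $\mu$, $W(q^\mu)$ is the value of the Whittaker functional on the image of the fixed vector under the Iwahori averaging operator of $q^\mu$. These operators commute, and their eigenvalues are those of the Jacquet module. For generic $t$ we therefore have, on the whole dominant cone,
$$
\delta^{-1/2}(q^\mu)\,W(q^\mu)=\sum_{\sigma}c_\sigma\,(\sigma t)^\mu,
$$
where $\sigma$ runs over signed permutations.

Fix a simple root. When $\mu$ is far from the other walls, $W$ agrees with a Whittaker function of the Jacquet module for the corresponding Levi subgroup of semisimple rank one [14, §6]. So the ratios of the $c_\sigma$ are the same as in rank one.

For the first $m-1$ simple roots, this is the spherical formula for $GL_2$. For the last root, put $\chi_n(t)=(t^{n+1}-t^{-n-1})/(t-t^{-1})$. There are two cases.

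- If $\nu=0$, the group is $PGL_2(\mathbb Q_q)$ and $J$ is the normalizer of $\Gamma_0(q)$. The fixed vector is the sum of the spherical vector and its Atkin–Lehner translate. Its normalized values are $\chi_n(t)+q^{1/2}\chi_{n-1}(t)$.
- If $\nu=1$, the group maps to $PGL_2(\mathbb Q_q(\sqrt d))$, where $q$ has valuation two. The normalized values are $\chi_{2n}(t^{1/2})=\chi_n(t)+\chi_{n-1}(t)$.

In both cases the values are $\chi_n+\theta\chi_{n-1}$, with $\theta=q^{(1-\nu)/2}$. With $l_i=\mu_i+m-i$, it follows that
$$
\delta^{-1/2}(q^\mu)\,W(q^\mu)=W(1)\,\frac{\det\big[(t_j+\theta)t_j^{l_i}-(t_j^{-1}+\theta)t_j^{-l_i}\big]}{\det\big[t_j^{m-i+1}-t_j^{-(m-i+1)}\big]} .
$$
The ratio is a Laurent polynomial in $t$, and the Jacquet integral is holomorphic. So the identity holds for all $t$. In particular, $W(1)=0$ implies $W=0$.

Multiply by $s_\mu(x)$ and sum over $\mu$. The Cauchy–Binet formula and Cauchy's determinant give
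$$
\sum_\mu\lambda_\varphi(q^\mu)s_\mu(x)=\prod_{i<j}(1-x_ix_j)\prod_i\frac{1+\theta x_i}{\prod_j(1-t_jx_i)(1-t_j^{-1}x_i)} .
$$
This is (6), with
$$
L_q(x)=\frac{(1+q^{1/2}x)^{1-\nu}\,(1-x)^{-\nu}}{\prod_j(1-t_jx)(1-t_j^{-1}x)} .
$$

*Proof of (a).* By unitarity, the standard parameters at each prime $p$ are bounded by $p^{C}$. They are also stable under complex conjugation, since they are stable under inversion. Now apply (6).

*The functional equation.* Shahidi [19] proves the functional equation of the partial standard $L$-function of a globally generic cusp form. His local $\gamma$-factors are multiplicative, and at the real place they are those of the Langlands parameter.

At $q$, the $\gamma$-factor is thus the product of those of the characters $t_j^{\pm1}$. When $\nu=1$, it also contains those of the trivial character and of the quadratic character $\chi_d$. When $\nu=0$, we use the identity $1+q^{1/2-s}=q^{1/2-s}(1+q^{s-1/2})$. In both cases we obtain $\xi(z,\varphi)=\pm\xi(-z,\varphi)$.

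For $\nu=0$ the sign is $\prod_j i^{2k_j+1}$. For $\nu=1$ this product must be divided by the real root number of $\chi_d$, since the global root number of $\chi_d$ is 1. The result is $(-1)^{\sum k_j+m(m+1)/2}$. Our parity conditions make the sign $+1$ in both cases.

*Proof of (c).* If $\nu=1$, then $J$ is special. The $J$-spherical constituent is the Langlands quotient of the principal series, so $L_q$ is its standard factor and the conductor is $q$.

If $\nu=0$, we use [20]. The representation $\pi$ lifts to $GL_{2m}$ compatibly at all places, and the Langlands exponents of $\pi_q$ are smaller than $\frac12$. Hence the series $L_q(q^{-s})=\sum_n\lambda_\varphi(q^n,1,\dots,1)q^{-ns}$ converges for $\Re s\ge\frac12$.

Let $q^a$ be the conductor of $\pi_q$, and put $\rho(s)=L_q(q^{-s})/L(s,\pi_q)$. Then $\rho$ has no pole for $\Re s\ge\frac12$. Comparison of the $\gamma$-factors gives
$$
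\rho(s)=\pm q^{(1-a)(1/2-s)}\rho(1-s).
$$
So $\rho$ is a polynomial in $q^{-s}$, of degree $1-a$ and with constant term 1. If $a=1$, then $\rho=1$. If $a=0$, the lift has level one and $\rho=1+q^{1/2-s}$. There are only finitely many lifts of level one with our fixed real component.

*Proof of (b).* Evenness was proved above. By Yamana's theorem [21], the poles of the completed standard $L$-function of a cusp form on an orthogonal group lie in $\frac12\mathbb Z\setminus\{\frac12\}$. Together with (c), this gives holomorphy for $|z|<\frac12$.
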